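# Exact Diameter of Sparse Disk Graphs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal D$ be a set of $n$ disks of arbitrary radii such that no point lies in more than $\lambda$ of them. For every fixed $\varepsilon>0$, we compute the exact diameter and all eccentricities of their intersection graph in $O(\lambda^4n^{1+\varepsilon})$ expected time. Within the same bound we build an exact distance oracle with polylogarithmic query time. For $\lambda=n^{o(1)}$ the running time is optimal up to the factor $n^{\varepsilon}$.

Sparse disk graphs contain large clique minors, so algorithms for planar distances do not apply to them. We show that their distances are encoded exactly by earliest arrival times in a periodic timetable on a planar graph. We then give nearest-site and farthest-site data structures for such timetables, using Voronoi diagrams that are never constructed explicitly.

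## 1 Introduction

Let $\mathcal D$ be a set of $n$ closed disks in the plane. The *disk graph* $G(\mathcal D)$ has a vertex for each disk and an edge for each intersecting pair. The *distance* $d(p,q)$ is the least number of edges on a path from $p$ to $q$. The *eccentricity* of $q$ is $\max_p d(p,q)$, and the *diameter* is the largest eccentricity.

The *ply* $\lambda$ of $\mathcal D$ is the largest number of disks with a common point. The graph has $O(\lambda n)$ edges and contains $K_\lambda$, so ply measures its sparsity. Disk graphs of bounded ply include all planar graphs and all disk graphs of bounded degree. Low-ply disk systems have also been proposed as a model for road networks [13].

For general sparse graphs, an $O(n^{2-\varepsilon})$-time diameter algorithm would refute the Strong Exponential Time Hypothesis [18]. For disk graphs, subquadratic algorithms were found only recently. Even for unit disks of bounded degree, we know of no worst-case bound with exponent below $7/4$. We consider the problem of determining the correct exponent for sparse disk graphs.

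### 1.1 Our results

The following theorem shows that this exponent is $1$.

**Theorem 1.** *Fix $\varepsilon>0$. Given $n$ disks of ply $\lambda$, the diameter and all eccentricities of their disk graph can be computed in $O(\lambda^4n^{1+\varepsilon})$ expected time. In the same time, one can build a data structure that returns the exact distance between any two disks in $\log^{O(1)}n$ time.*

Our algorithms are Las Vegas and run on the real RAM. Exponents of logarithms depend on $\varepsilon$.

Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng [7] gave the first truly subquadratic diameter algorithm for unit disks, with running time $n^{2-1/18+o(1)}$. Their algorithm for graphs of bounded distance VC-dimension takes $\tilde O(mn^{7/8})$ time on disk graphs with $m$ edges. Bae, Oh, et al. [2] obtained $\tilde O(n^{2-1/12})$ time for unit disks and $\tilde O(n^{2-1/16})$ time for arbitrary disks; see also [22]. They also gave an exact oracle with $\tilde O(n^{2-1/24})$ preprocessing time. Theorem 1 improves all these bounds when $\lambda\le n^{1/5}$. It gives no improvement for dense disk graphs.

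We derive Theorem 1 from a result on timetables, which are defined in Section 2. Informally, a $\kappa$-timetable has at most $\kappa$ departure times per period at each vertex, and a site is a starting vertex with a starting time.

**Theorem 2.** *Fix $\varepsilon>0$. A planar $\kappa$-timetable with $N$ vertices can be preprocessed in $O(\kappa N^{1+\varepsilon})$ expected time so that earliest-arrival queries take $\log^{O(1)}N$ time. Afterwards, any $k\le N^{O(1)}$ sites can be preprocessed in $k^{1+\varepsilon}\log^{O(1)}N$ expected time so that the first and the last of them to reach a query vertex can be found in $\log^{O(1)}N$ time.*

#### 1.1.1 Our approach

At each point of the plane, sort the disks covering it by how deep the point lies in them. Given a source disk, consider the statements "some disk in this prefix has distance at most $\alpha$" and "every disk in this prefix has distance at most $\alpha$". At a fixed point these statements are totally ordered by implication, so they can serve as times. Implications between adjacent regions of the plane then form a planar timetable.

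Arrival times are not additive, and optimal journeys to a common destination can cross. What survives from planar distances is that every Voronoi cell is a subtree of its site's tree. We show that this property suffices for nearest-site and farthest-site queries, provided that each site's tree and its dual tree can be searched. Conversely, a nearest-site structure on a separator lets us search both trees of a new site. We alternate these two steps.

#### 1.1.2 Applications

Besides Theorem 1, we obtain an almost-linear connectivity test for planar temporal graphs with few time labels at each vertex. An unweighted planar digraph is a $1$-timetable, so Theorem 2 also covers these graphs without a disk representation.

### 1.2 Other related work

**Diameter of intersection graphs.** Bringmann et al. [5] proved conditional quadratic lower bounds for several kinds of objects. Duraj, Konieczny, and Potępa [12] gave subquadratic algorithms when the diameter is small. Additive approximations appear in [8, 11], and random geometric graphs are treated in [3].

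**Planar graphs.** Cabello [6] introduced Voronoi diagrams for planar diameter. His bound was improved to $\tilde O(n^{5/3})$ by Gawrychowski et al. [14] and to $\tilde O(n^{3/2})$ by Zheng and Prigan [21]. Abboud, Mozes, and Weimann [1] asked for almost-linear time. Almost optimal exact oracles are due to Charalampopoulos et al. [9], and Mozes and Prigan [17] construct them in almost-linear time. All these results assume additive lengths.

**Techniques we use.** Our recursion over divisions follows the plan of [9]. Finding Voronoi vertices by searching implicit primal and dual trees is an idea of [17], and the behavior of three-site diagrams is known for additive lengths [6, 14]. Point location by cutting cells along shortest paths appears in [9] for planar graphs and in [4] for polygons. The sampling recursion is Clarkson's [10], and Section 6.2 uses the hitting argument of Ullman and Yannakakis [20]. Lemma 9 is an analogue of the linear bound for farthest-site abstract Voronoi diagrams [16].

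**Outline.** Section 2 gives the definitions and Section 3 an overview. Section 4 develops primitives for bisectors, and Section 5 builds the site data structures. Section 6 completes the proof of Theorem 2. Section 7 proves Theorem 1.

## 2 Preliminaries

**Timetables.** Let $H$ be a simple planar graph with $N$ vertices. A *dart* is an oriented edge. A *connection* is a dart with a departure time $\tau$ and an arrival time $\tau'\ge\tau$. It repeats with period 1: for each integer $j$ it provides a *ride* with times $\tau+j$ and $\tau'+j$. Connections are numbered. In a *$\kappa$-timetable*, each vertex has at most $\kappa$ departure times modulo 1, and each dart has at most one connection for each of them.

If $D$ is the longest duration of a connection, every reachable vertex can be reached in less than $N(1+D)$ time. A *filler* is a connection with departure time 0 and duration $N(1+D)$. Adding fillers changes no finite earliest arrival time. After increasing $\kappa$ by one, we may therefore assume that $H$ is a simple plane triangulation with $N\ge4$, that every dart has a connection, and that 0 counts as a departure time at every vertex.

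**Sites and journeys.** To break ties we use *clocks*. A clock is a pair $(\tau,h)$ of a time and a nonnegative integer, and clocks are ordered lexicographically. With clock $(\tau,h)$ one may take any ride departing at time $\tau$ or later. If the ride arrives at time $\tau'$, the clock becomes $(\tau',0)$ when $\tau'>\tau$ and $(\tau,h+1)$ when $\tau'=\tau$. Thus a ride strictly increases the clock, and the new clock is a nondecreasing function of the old one.

A *site* is a vertex, called its *root*, with an initial clock. A *journey* is a site followed by a possibly empty sequence of rides that can be taken in turn. We order all journeys ending at a given vertex by these rules, applied in order:

1. The smaller final clock comes first.
2. An empty journey comes first.
3. The journey whose last connection has the smaller number comes first.
4. If the last rides are identical, delete them and compare the remaining journeys.

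Let $J_s(x)$ be the least journey from site $s$ to vertex $x$. Write $s\prec_x t$, and say that $s$ *precedes* $t$ at $x$, if $J_s(x)<J_t(x)$.

**Lemma 1.**

1. *If $J<J'$ and a ride $e$ can follow $J'$, then it can follow $J$, and $Je<J'e$.*
2. *The journeys $J_s(x)$ exist and form a spanning tree $T_s$.*
3. *If $s\prec_x t$, then $s$ precedes $t$ at every ancestor of $x$ in $T_s$.*
4. *The rides of $J_s(x)$ depend only on $x$, the root of $s$, and the first departure time available to $s$ at its root.*
5. *If $J_s(x)$ and $J_t(x)$ share a ride, they agree from that ride onward.*

*Proof.* Part 1 follows from monotonicity of clocks and rule 4.

For part 2, Dijkstra's algorithm finds the least clock at every vertex. For a nonroot vertex $x$, take the lowest-numbered ride $e$ that attains this clock from the least clock at its tail $u$. By part 1 and induction on the clock, $J_s(u)e$ is the least journey to $x$.

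For part 3, if $t\prec_u s$ at this parent $u$, then $J_t(x)\le J_t(u)e<J_s(u)e=J_s(x)$.

For part 4, let $\tau$ be the first available departure time. Changing the initial clock while keeping $\tau$ preserves the possible ride sequences. It shifts the integer part of the clock equally for all nonempty journeys arriving at time $\tau$, and it changes no later clock. Their order is therefore unchanged.

For part 5, the portion of $J_s(x)$ after a ride $e$ is the least journey from the head of $e$ with the clock reached there. By part 4, it depends only on $e$ and $x$. ∎

By part 4, each vertex is the root of at most $\kappa$ *types* of sites, up to integer shifts of time.

**Voronoi diagrams.** In the *diagram* of a set of sites, the *cell* of $s$ consists of the vertices at which $s$ is first. By Lemma 1(3), a cell is empty or is a subtree of $T_s$ containing the root. An *$s$–$t$ dart* goes from the cell of $s$ to the cell of $t$. A face is *trichromatic* if its vertices lie in three different cells.

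The *bisector* $B(s,t)$ is the set of $s$–$t$ darts in the diagram of $\{s,t\}$. Since both cells are connected, a nonempty bisector is dual to a simple cycle. For a third site $v$, define
$$I_v(s,t)=\{(u,w)\in B(s,t): s\prec_u v \text{ and } t\prec_w v\}.$$
These are the $s$–$t$ darts in the diagram of $\{s,t,v\}$.

**Tours and cotrees.** Walking around $T_s$ meets every dart of $H$ once, near its tail. We call this cyclic order the *tour* of $s$. If $C$ is a subtree containing the root, the darts with tails in $C$, taken in tour order, form the *walk around $C$*. Two consecutive darts of this walk bound a corner of a face, and every corner at a vertex of $C$ arises in this way. The tail of each dart is an endpoint of the previous dart. The tour orders $B(s,t)$ in the same way as its dual cycle does.

The edges outside $T_s$ are dual to a spanning tree on the faces, called the *cotree*. The two *sides* of a cotree edge are the two sides of its fundamental cycle. They correspond to the two arcs into which its darts cut the tour.

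**Observation 1.** *Let $d_1,d_2$ be darts leaving $C$ whose heads are joined by a path outside $C$. This path, the two darts, and the tree path between their tails form a cycle. The walk around $C$ crosses the cycle only at $d_1$ and $d_2$, so its two arcs lie on different sides of the cycle.*

**Divisions.** Klein, Mozes, and Sommer [15] divide a plane triangulation, in linear time and for any sufficiently large $r$, into $O(N/r)$ regions. Each region has $O(r)$ vertices, $O(\sqrt r)$ vertices shared with other regions, and $O(1)$ holes. Their construction splits along cycles and assigns each face to one region.

Split the faces of each region into components connected through edges, and call these *pieces*. Each component of the complement of a piece contains a hole of its region, so there are $O(1)$ such components. Each is bounded by a simple cycle, because both it and its complement are connected in the dual. The edges of these cycles join shared vertices. By planarity, their total length is $O(\sqrt r)$ for one piece and $O(N/\sqrt r)$ over all pieces.

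For a piece $P$, let $H_P$ be the following timetable. Keep the edges and numbered connections of $P$. Put a new vertex in each complementary component, and join it to the bounding cycle in both directions by fillers of $H$. This is a $\kappa$-timetable on a simple triangulation of size $O(|P|)$.

## 3 Algorithm overview

Fix a small constant $\delta>0$. The notation $\tilde O$ hides factors polylogarithmic in the size of the original input. An operation is *fast* if it takes $\tilde O(1)$ worst-case time. Fast procedures will call one another, but only to a depth bounded in terms of $\delta$.

**Definition 1.** A site $s$ is *accessible* if the following operations are fast.

- **(A1)** Given $x$ and $i$, return the number of rides of $J_s(x)$ and its $i$-th ride.
- **(A2)** Find a hidden face, given an oracle that tells on which side of any cotree edge of $s$ the face lies.

An explicitly stored tree supports (A1) by ancestor queries. It supports (A2) by centroid search, since the cotree has degree at most three. Making one site accessible makes all sites of its type accessible.

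Section 5 proves the following lemma.

**Lemma 2.** *A set of $k$ accessible sites can be preprocessed in $\tilde O(k^{1+\delta})$ expected time so that finding the first or the last site at any vertex is fast. All trichromatic faces of its diagram can be listed within the same bound.*

Section 6 uses Lemma 2 to make a new site accessible from sites on a separator around it. The cost depends almost linearly on the size of the separator. We first treat the boundary vertices of a coarse division, then those of finer divisions, and finally all vertices.

## 4 Bisector primitives

All sites in this section are accessible. Several operations follow from (A1) by binary search:

- We can compute the clock of $J_s(x)$.
- We can compare two sites at $x$ by deleting the common suffix of their journeys, using Lemma 1(5).
- We can compare darts in a tour by finding where two tree paths branch. This also tells on which side of a cotree edge a known face lies.
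- We can find where a path from the root of $T_s$ leaves the cell of $s$ in a diagram of $O(1)$ sites.

**Lemma 3.** *Read $B(s,t)$ in either direction from a given dart $d_0$. Suppose a fast predicate holds exactly on a nonempty prefix of this sequence. Then finding the last dart of the prefix is fast.*

*Proof.* Let $g$ be the face just before $d_0$, and let $f$ be the face just after the prefix. We find $f$ using (A2) for $s$.

The fundamental cycle of a cotree edge $e$ contains at most three bisector edges: $e$ itself, and one on the root path to each endpoint of $e$. We find these edges and evaluate the predicate on them. The prefix is a dual walk from $g$ to $f$. Hence $f$ and $g$ are on the same side of $e$ exactly when an even number of these edges belong to the prefix. This answers the oracle question. ∎

Using tour order as the predicate, we can in particular find the bisector darts just before and just after any position in the tour.

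**Lemma 4.** *The set $I_v(s,t)$ is a cyclic interval of $B(s,t)$, possibly empty or full. Computing this interval and the trichromatic faces of $\{s,t,v\}$ is fast.*

*Proof.* Let $C$ be the cell of $s$ in the diagram of $\{s,t\}$, and let $d_1,d_2\in I_v(s,t)$. Apply Observation 1, joining their heads in $T_t$. The resulting cycle avoids the cell of $v$ in the diagram of $\{s,t,v\}$, so that cell lies on one side of it. Every bisector dart outside $I_v(s,t)$ has an endpoint in that cell. Thus one of the two bisector arcs between $d_1$ and $d_2$ lies wholly in $I_v(s,t)$. This proves the first statement.

We test at the roots whether one of the three cells is empty, in which case the answer is immediate. Otherwise, the trichromatic faces are exactly the faces at which $B(s,t)$ enters or leaves $I_v(s,t)$. It suffices to find these faces. If there are none, testing one bisector dart decides whether the interval is empty or full. Such a dart lies on the tree path between the two roots.

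Finding the trichromatic faces is symmetric in the three sites. A tree path between two roots gives a dart joining two cells. Rename the sites so that it is an $s$–$t$ dart and $s$ precedes $t$ at the root of $v$. This root then lies in $C$. Choose a corner at it, and find the consecutive bisector darts $d_1,d_2$ around that corner.

Suppose both darts belong to $I_v(s,t)$. The cycle above separates the root of $v$ from all other bisector darts, so the interval is full. Otherwise, we know one dart inside the interval and one outside it. Two applications of Lemma 3 find its ends, with the predicate that a dart belongs to the interval and comes before the known outside dart. ∎

**Corollary 1.** *Given a position in the tour of $s$, finding the next $s$–$v$ dart of the diagram of $\{s,t,v\}$ is fast. This includes the case $t=s$.*

*Proof.* Find the next dart of $B(s,v)$. If $t\ne s$ and this dart is outside $I_t(s,v)$, return the first dart of that interval instead, if there is one. ∎

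## 5 Nearest-site and farthest-site queries

We now prove Lemma 2 for a set $S$ of $k$ sites. A *nearest query* is a face, and its answers are the first sites at its three vertices. A *farthest query* is a vertex, and its answer is the last site there.

### 5.1 The sampling framework

Let $R$ consist of $b$ independent random elements of $S$, where $b$ is a large constant. For each kind of query, we will assign the queries to $O(b)$ *groups*. Each group has at most three *members*, which are sites, and a rule specifying which sites *conflict* with it. We require the following properties, with absolute constants in $O(b)$ and $O(1)$.

- **(G1)** Computing the groups, finding the group of a query, and testing a conflict are fast.
- **(G2)** Each group's conflict rule is one of $O(1)$ rules determined by four sites of $R$. No site of $R$ conflicts with the group.
- **(G3)** Every answer to a query is a member of its group or conflicts with it.

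**Lemma 5.** *If such groups exist for both kinds of queries, then Lemma 2 holds.*

*Proof.* Fix four of the draws and a rule they determine. If more than $10k\ln b/b$ sites conflict under this rule, the other draws miss them all with probability at most $b^{-5}$. By (G2) and a union bound, with probability at least $1/2$ every group has at most $10k\ln b/b$ conflicts. We resample until this holds.

For each group, we recurse on its members and conflicting sites, stopping when fewer than $b$ sites remain. The expected time satisfies
$$T(k)\le \tilde O(k)+O(b)\,T(11k\ln b/b).$$
This gives $T(k)=\tilde O(k^{1+\delta})$ when $b$ is large enough in terms of $\delta$. By (G3), a query descends through $O(\log k)$ nodes to a leaf containing all its answers.

In particular, the three sites of a trichromatic face occur together in some leaf. We apply Lemma 4 to every triple in every leaf and check each resulting face with a query. ∎

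### 5.2 Groups for nearest queries

Fix in advance a starting dart $\theta_0$ at the root of each site. Let $s\in R$ have a nonempty cell $C$ in the diagram of $R$. Walk around $C$ from $\theta_0$ back to $\theta_0$, and label each dart by the site of $R$ that is first at its head.

Let $t_i$ denote the label of $\theta_i$. Define $\theta_{i+1}$ as the next dart whose label is neither $s$ nor $t_i$, or as the final $\theta_0$ if there is no such dart. The portion of the walk from $\theta_i$ to $\theta_{i+1}$, including both darts, is a *sector*.

The sectors are the groups. To assign a face to a group, take any of its corners and the sector containing that corner. The members of the sector above are $s,t_i,t_{i+1}$. A site $v\notin\{s,t_i\}$ conflicts with it if either

- (a) $v$ precedes all the members at some endpoint of $\theta_i$ or $\theta_{i+1}$, or
- (b) an $s$–$v$ dart of the diagram of $\{s,t_i,v\}$ lies strictly between $\theta_i$ and $\theta_{i+1}$ in the tour of $s$.

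**Lemma 6.** *There are $O(b)$ sectors, and they satisfy (G1)–(G3).*

*Proof.* By Observation 1 and connectivity of cells, two labels $t,v\ne s$ cannot occur in the order $t,v,t,v$. Hence a cell with $q$ neighboring cells has $O(q+1)$ sectors. The adjacency graph of the cells is planar, so the total is $O(b)$.

No $v\in R$ satisfies (a). Suppose one satisfies (b) with a dart $d$. If the tail of $d$ is in $C$, its label is neither $s$ nor $t_i$, contrary to the choice of $\theta_{i+1}$. Otherwise, let $d'$ be the dart by which the tree path to that tail leaves $C$. The head of $d'$ is in the cell of $s$ in the diagram of $\{s,t_i,v\}$, so its label is again neither $s$ nor $t_i$. All darts after $d'$ up to $d$ have tails outside $C$. Thus $d'$ lies strictly between $\theta_i$ and $d$, giving the same contradiction.

It follows that we can compute $\theta_{i+1}$ by applying Corollary 1 to $\{s,t_i,v\}$ for each $v\in R\setminus\{s,t_i\}$ and taking the earliest result, stopping at the final $\theta_0$. The same corollary tests (b). This proves (G1).

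Unless it is the final $\theta_0$, the dart $\theta_{i+1}$ is the first $s$–$t_{i+1}$ dart after $\theta_i$ in the diagram of $\{s,t_i,t_{i+1}\}$. Here $\theta_i$ is either the fixed dart $\theta_0$ or an $s$–$t_i$ dart. Since labels do not alternate, all $s$–$t_i$ darts give the same result. The four sites $s,t_{i-1},t_i,t_{i+1}$ therefore determine the conflict rule up to $O(1)$ choices, where $t_{i-1}$ is not needed for $i=0$. This proves (G2).

For (G3), an answer $v$ is first in $S$ at an endpoint of some dart of the sector. If $v\in R$, it is a member. Otherwise, take the earliest dart of the sector with an endpoint at which $v$ precedes all of $R$. If this dart is $\theta_i$ or $\theta_{i+1}$, then (a) holds. If not, its tail is an endpoint of the previous dart. So $s$ precedes $v$ at the tail, $v$ precedes all of $R$ at the head, and (b) holds. ∎

### 5.3 Groups for farthest queries

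We first prune $R$, deleting one site at a time. While some remaining site $v$ precedes another remaining site $a$ at the root of $a$, delete $v$. Afterwards every site is first at its own root. Then, while $I_v(a,c)=\emptyset$ for three remaining sites, delete $v$. Let $R'$ be the set that remains. The *witnesses* of a deletion are $a$ and $c$, where $c=a$ for the first kind.

**Lemma 7.** *If $v$ is deleted, then on every edge of $H$ there is a witness that $v$ precedes at both endpoints.*

*Proof.* For the first kind, $v$ precedes $a$ everywhere by Lemma 1(3). For the second kind, suppose each of $a,c$ precedes $v$ at some endpoint of an edge. Their tree paths to these endpoints, joined by the edge if necessary, connect their roots. This walk avoids the cell of $v$ in the diagram of $\{a,c,v\}$. It therefore contains an $a$–$c$ dart, a contradiction. ∎

If $R'=\{s\}$, we use one group with member $s$. A site $v$ conflicts with it if $s$ precedes $v$ at the root of $s$. Lemma 7, applied in reverse order of deletion, gives (G2), and Lemma 1(3) gives (G3).

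Now suppose $|R'|\ge2$. For $s,t\in R'$, call a dart of $B(s,t)$ *free* if it belongs to no $I_v(s,t)$ with $v\in R'\setminus\{s,t\}$. The groups are the maximal runs of free darts along the bisectors. A run on $B(s,t)$ has members $s,t$, and another site $v$ conflicts with it if $I_v(s,t)$ meets it.

**Lemma 8.** *Queries can be assigned to runs so that (G1)–(G3) hold.*

*Proof.* For a query $x$, let $s$ be the last site of $R'$ at $x$. The path to $x$ in $T_s$ crosses $B(s,t)$ exactly once for each other $t\in R'$. Let $(u,w)$ be the deepest of these crossing darts. Among the sites whose bisectors are crossed at $(u,w)$, let $t$ be the last at $w$.

Every other $v\in R'$ satisfies $v\prec_u s$ or $v\prec_w t$. Thus $(u,w)$ is free, and we assign $x$ to its run. If $s\prec_x v$ for some $v\in S$, Lemma 1(3) gives $s\prec_u v$ and $t\prec_w s\prec_w v$. Hence $v$ conflicts with the run, proving (G3). Lemma 4 gives (G1).

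A run is determined by $s,t$ and at most two sites whose intervals bound it. For a free dart $(u,w)$, every $v\in R'$ satisfies $v\preceq_u s$ or $v\preceq_w t$. This property extends to the deleted sites in reverse order of deletion. Indeed, if it failed for $v$ but held for its witnesses, each witness would precede $v$ at $u$ or at $w$, contrary to Lemma 7. This proves (G2). ∎

**Lemma 9.** *There are $O(b)$ runs.*

*Proof.* Put $m=|R'|$. The case $m=2$ is immediate, so assume $m\ge3$.

For $Y\subseteq R'$ with $|Y|\ge3$, consider the dual graph of the edges joining different cells in the diagram of $Y$. Its faces correspond to the $|Y|$ cells. If it were disconnected, some cell, say that of $v$, would separate the cells of two sites $a,c$. The cell of $v$ only grows in the diagram of $\{a,c,v\}$, so $I_v(a,c)$ would be empty. Pruning excludes this.

The graph is therefore connected. Its vertices have degree two or three, so Euler's formula gives exactly $2|Y|-4$ trichromatic faces. In particular, every $I_v(s,t)$ with sites in $R'$ is a nonempty proper interval.

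For each unordered pair $\{s,t\}$, regard its bisector as a circle. Regard each $I_v(s,t)$ as the closed arc from its first dart to its last. The number of free runs is at most the Euler characteristic $\chi$ of the union of these arcs. By inclusion–exclusion, this equals
$$\sum_{\emptyset\ne Q\subseteq R'\setminus\{s,t\}}(-1)^{|Q|+1}\,\chi\Big(\bigcap_{v\in Q}I_v(s,t)\Big).$$

The Euler characteristic in each term counts the maximal runs of $s$–$t$ darts in the diagram of $Y=Q\cup\{s,t\}$. Each such run has two ends at trichromatic faces, and each trichromatic face is an end of three runs. Summed over the pairs in $Y$, the count is $3(|Y|-2)$. The number of free runs over all unordered pairs is thus at most
$$\sum_{j=3}^{m}(-1)^{j-1}\binom mj\,3(j-2)=3(m-2).$$
The equality follows from $\sum_{j=0}^m(-1)^j\binom mj(j-2)=0$. ∎

This completes the proof of Lemma 2.

## 6 Making every site accessible

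### 6.1 Gluing along separators

Let $s$ be a site of $H$. Partition the faces into at least two *zones*, each bounded by $O(1)$ simple cycles. Let $Z$ consist of the vertices of these cycles and the root of $s$. For a zone $P$, let $Z_P$ be the set of vertices of $Z$ on its faces, and put $k=\sum_P|Z_P|$.

Each zone has a *host*, which is either $H$ or, if the zone is a piece, $H_P$. We assume that all sites rooted in $Z_P$ are accessible in the host of $P$.

**Lemma 10.** *Given the clock of $J_s(y)$ for every $y\in Z$, we can make $s$ accessible in $\tilde O(k^{1+\delta})$ expected time.*

For $y\in Z$, let $\hat y$ be the site with root $y$ and this clock. For each zone $P$, apply Lemma 2 in its host to the sites $\hat y$ with $y\in Z_P$. The *owner* of a vertex $x$ is the last vertex of $Z$ on $J_s(x)$.

**Observation 2.** *Let $x$ be a vertex of zone $P$ with owner $y$. Then $y\in Z_P$, the site $\hat y$ is first at $x$ in the host, and its least journey there is the suffix of $J_s(x)$ after $y$.*

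*Proof.* All faces around a vertex outside $Z$ belong to one zone. Tracing backward from $x$ therefore shows that the suffix $\sigma$ lies in $P$.

Let $J\ne\sigma$ be a host journey to $x$ from some $\hat z$ with $z\in Z_P$. If it uses a filler added to the host, it arrives later than $\sigma$. Otherwise $J_s(z)J$ is a journey from $s$ in $H$. Delete the common last rides of $\sigma$ and $J$, reaching a vertex $u$. The remainder of $\sigma$ has the least clock that $s$ can attain at $u$.

If this remainder is empty, it is the smaller journey. Otherwise $u\notin Z$, so the remainder of $J$ is nonempty too. The two remainders have different last rides, and they compare as their extensions back to $s$ do. Again the remainder of $\sigma$ is smaller. Lemma 1(1) now gives $\sigma<J$. ∎

*Proof of Lemma 10.* We implement the two operations in turn.

**Operation (A1).** We first find the last ride of $J_s(y)$ for each nonroot $y\in Z$. The portion of this journey after the previous vertex of $Z$ lies in one zone. Consider, over all zones $P$ containing $y$, the host journeys to $y$ from sites $\hat z$ with $z\in Z_P\setminus\{y\}$. Each extends to a journey from $s$ or is too late. So the least pair of final clock and last connection number identifies the required ride.

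To exclude $\hat y$ from a query, number the sites of each zone in binary. For each bit position and bit value, apply Lemma 2 to the corresponding subset. Query the subsets that omit $\hat y$.

Observation 2 gives the owner of the tail of each ride found. These owners are the parents in a tree on $Z$. Store this tree with jump pointers and cumulative ride counts. To answer (A1), find the owner of $x$, locate the portion containing the requested ride, and use (A1) in its host if necessary.

**Cutting the cotree.** Call an edge *mixed* if its endpoints have different owners. Call a face *special* if it has three owners, or is incident to a mixed edge of $T_s$ or to a zone boundary edge. There are $O(k)$ special faces, and Lemma 2 lists those with three owners. A *portal* is a mixed cotree edge of a special face.

Deleting the portals cuts the cotree into *blocks*. Every zone boundary edge is a portal or a tree edge, so each block lies in one zone.

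We claim that each block is incident to $O(1)$ portals. Let $M$ be the dual graph of the mixed edges. Its faces correspond to the owners, so its cycle rank is $|Z|-1$. Deleting its $|Z|-1$ tree edges leaves a forest $M'$ in the cotree. Hence $M'$ has the same components as $M$, viewed as vertex sets.

A block and a component of $M'$ are subtrees of the cotree, so their intersection is connected. It contains no portal, and so is a single special face or a path of nonspecial faces. It is incident to at most three portals. It remains to show that only $O(1)$ components of $M$ meet a zone $P$.

The incidence graph between the components and the faces of a plane graph is a tree. A bounding cycle of $P$ gives a closed walk in this tree for $M$, visiting each of its owners once. All edges of the cycle must therefore belong to a single component. If $P$ has $h$ bounding cycles, their components join the owners in $Z_P$ into at most $h+1$ subtrees. Every other component meeting $P$ is incident to two owners in $Z_P$, and thus joins two of these subtrees. There are at most $h$ such components, which proves the claim.

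Sorting the portal darts in tour order gives the tree of blocks. This tree has bounded degree, so centroid search finds the block of a hidden face with $O(\log k)$ questions.

**Operation (A2).** Suppose the hidden face $f$ lies in block $K$ of zone $P$. Follow the cotree from any portal of $K$ to $f$, starting by crossing that portal. Let $d$ be the last mixed edge crossed, and let $g$ be the next face. Consecutive edges crossed share a vertex. Hence all edges crossed after $d$ have a single owner $y$, which also owns an endpoint of $d$. Let $z$ own the other endpoint.

If $d$ is not a portal, follow mixed edges backward from $d$ through nonspecial faces until a portal is reached. These edges all have owners $y,z$. In either case, $K$ has a portal $d_0$ with the following property. The cotree path from $d_0$ to $f$ follows $B(\hat y,\hat z)$ in the host up to $g$, and then crosses only edges of $P$ with both endpoints owned by $y$.

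Suppose we know $d_0$ and $y$. We find $g$ by Lemma 3 in the host. The predicate is that an edge lies on the cotree path from $d_0$ to $f$. For an edge other than $d_0$, we check that it is a cotree edge of $s$ and ask whether it separates $f$ from the face of $K$ at $d_0$.

Next we run (A2) for $\hat y$ in the host. Suppose it asks about an edge $e$.

- If $e$ is an edge of $P$ with both endpoints owned by $y$, Observation 2 shows that its fundamental cycle is the same for $\hat y$ and for $s$. We pass the question to our oracle.
- Otherwise we answer with the side containing $g$. This is correct because the path from $g$ to $f$ crosses only cotree edges of $\hat y$ other than $e$.

The search returns $f$. Since there are only $O(1)$ choices for $d_0$ and $y$, we try them all, abandoning any run that fails or exceeds the time bound for a correct choice. We verify a returned face by asking about its cotree edges. ∎

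### 6.2 Global preprocessing

Let $N_0$ be the size of the original timetable, and set $\rho=N_0^{\delta}$. We may assume that $\rho$ exceeds a sufficiently large constant. The following recursive procedure makes every site of an $N$-vertex timetable $H$ accessible.

If $N\le\rho^2$, compute and store the trees of all $\kappa N$ types. Otherwise, let $r_i=N/\rho^i$ for $1\le i\le\ell$, where $\ell$ is the largest index with $r_\ell\ge\rho$. Compute a division for each $r_i$, and recursively preprocess $H_P$ for each of its pieces. Let $Z_i$ be the set of vertices on the bounding cycles of the $i$-th division, and let $Z_{\ell+1}$ contain all vertices. We process these sets in order.

**Sites rooted in $Z_1$.** The zones are the pieces $P$ of the first division, with hosts $H_P$. Here $k=O(\sqrt{N\rho})$. By Lemma 10, it suffices to compute the clocks of a site at all vertices of $Z_1$.

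Process the vertices of $Z_1$ in random order. A vertex is *finished* once all its types are accessible. For a site $s$ at the $j$-th vertex, label its root with its initial clock and label the other vertices of $Z_1$ with $\infty$. Regard each finitely labeled vertex as a site, and repeat the following round until no label changes:

1. For each piece $P$, apply Lemma 2 in $H_P$ to its labeled boundary vertices.
2. Apply Lemma 2 in $H$ to the labeled finished vertices.
3. Query each vertex of $Z_1$ in its pieces and in $H$, and keep the least clock found.

A round takes $\tilde O(k^{1+\delta})$ expected time. By monotonicity, no label falls below the true clock.

Each portion of $J_s(y)$ between consecutive vertices of $Z_1$ lies in a piece. After $i$ rounds, the first $i$ vertices of $Z_1$ after the root on this journey therefore have correct labels. It follows that the final labels are correct and that there are at most $k+1$ rounds. Moreover, $y$ is correct one round after any finished vertex on $J_s(y)$ becomes correct.

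Conditioned on the $j$-th vertex, the finished vertices form a uniformly random $(j-1)$-subset of the others. For $j\ge2$, they miss a fixed set of $\lceil 2k\ln k/(j-1)\rceil$ other vertices with probability at most $k^{-2}$. A union bound over the at most $k$ journeys shows that the expected number of rounds is $O((k/j)\log k)$. This also holds for $j=1$.

Summing over $j$ and all types gives $\tilde O(\kappa k^{2+\delta})$ expected time. The structures built during the rounds are discarded. In particular, the final structure for one vertex of $Z_1$ never calls that of another.

**Sites rooted in $Z_{i+1}\setminus Z_i$.** The root of such a site $s$ is interior to a piece $P$ of the $i$-th division. We use two zones: $P$, with host $H_P$, and its complement, with host $H$. The required sites in $H$ are rooted in $Z_i$ and are already accessible.

Label the boundary vertices of $P$ with the clocks attained by $s$ in $H_P$. Apply Lemma 2 in $H$ to the resulting sites, and query every boundary vertex $y$. No label is too small, and the first boundary vertex on $J_s(y)$ has the correct label. The queries therefore return the true clocks. Lemma 10 now makes $s$ accessible, for a total of $\tilde O(r_i^{(1+\delta)/2})$ expected time.

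### 6.3 Time analysis

Apart from recursive calls, the costs are as follows.

- The base case takes $\tilde O(\kappa N^2)$ time, with $N\le\rho^2$.
- Processing $Z_1$ takes $\tilde O(\kappa(N\rho)^{1+\delta/2})$ time.
- For $i<\ell$, processing $Z_{i+1}$ takes $\tilde O(\kappa N r_{i+1}^{-1/2}r_i^{(1+\delta)/2})$ time.
- Processing $Z_{\ell+1}$ takes $\tilde O(\kappa N\rho^{1+\delta})$ time, since $r_\ell<\rho^2$.

Each bound is $\tilde O(\kappa N\rho^2)$. The recursive instances have total size $O(N/\delta)$, and each has $O(N/\rho)$ vertices. The recursion thus has depth $O(1/\delta)$, and the total expected time is $\tilde O(\kappa N_0^{1+2\delta})$.

The structure of a site calls only structures in recursive instances and structures for the preceding set $Z_i$. These calls nest to depth $O(1/\delta^2)$, so all operations are indeed fast. Taking $\delta=\min(\varepsilon,1)/3$ and applying Lemma 2 proves Theorem 2.

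## 7 Applications

### 7.1 Diameter and distances in disk graphs

We now prove Theorem 1. Assume that $n\ge2$ and that the graph is connected; otherwise we treat its components separately. For a disk $p$ with center $c_p$ and radius $r_p$, define
$$\varphi_p(z)=|z-c_p|-r_p.$$

Let $\mathcal A$ be the arrangement of the bounding circles and, for each pair $p,q$ whose circles cross, the arc of $\varphi_p=\varphi_q$ inside $p\cap q$. We assume general position: no circles are tangent, no curves overlap, and no center lies on a curve. An infinitesimal enlargement of the disks, followed by a smaller perturbation, ensures this without changing the graph or the ply.

We call the two-dimensional cells of $\mathcal A$ *tiles*. Within a tile $\sigma$, the disks covering a point form a fixed list $L_\sigma$ when sorted by increasing $\varphi$. Let $L_\sigma[i]$ be the set of its first $i$ disks.

**Lemma 11.** *The arrangement $\mathcal A$ has size $O(n\lambda^3)$. It can be built, together with all lists, in $\tilde O(n\lambda^4)$ time.*

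*Proof.* Any disk of radius at least $r_p$ that meets $p$ contains a disk of radius $r_p$ lying within distance $3r_p$ of $c_p$. Comparing areas shows that there are at most $9\lambda$ such disks. Charging each set to its smallest disk, there are $O(n\lambda^3)$ sets of at most four pairwise intersecting disks.

Each curve lies in the one or two disks defining it. Two intersecting curves thus come from such a set, and they meet $O(1)$ times. This bounds the size.

One plane sweep finds the crossing circles, and a second builds $\mathcal A$. Crossing a circle adds or removes the last disk of a list, and crossing an arc swaps two disks. A traversal therefore computes each list in $O(\lambda)$ time. ∎

**The timetable.** Its vertices are the tiles with nonempty lists. Two tiles are adjacent if they share an edge of $\mathcal A$, so the graph is planar. Put $\mu=1/(3\lambda)$. For each dart $(\sigma,\sigma')$ and each $1\le i\le|L_\sigma|$, add the following connections whenever the index $j\ge1$ exists.

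- An *outward* connection departs at $i\mu$ and arrives at $j\mu$, where $j$ is least with $L_\sigma[i]\subseteq L_{\sigma'}[j]$.
- An *inward* connection departs at $-i\mu$ and arrives at $-j\mu$, where $j$ is greatest with $L_{\sigma'}[j]\subseteq L_\sigma[i]$.

Both have nonnegative duration. This is a $2\lambda$-timetable with $O(n\lambda^3)$ vertices.

For a disk $p$, let $\sigma_p$ be the tile containing $c_p$, and let $i_p$ be the position of $p$ in its list. Let $s_p$ be the site with root $\sigma_p$ and clock $(i_p\mu,0)$. Write $a(p,q)$ for the earliest arrival time of $s_p$ at $\sigma_q$.

**Lemma 12.** *For distinct disks $p$ and $q$, we have $d(p,q)=\lceil a(p,q)+i_q\mu\rceil$.*

*Proof.* For each tile $\sigma$, integer $\alpha$, and $1\le i\le|L_\sigma|$, attach the following statements to times at $\sigma$:

- At time $\alpha-i\mu$: *every* disk in $L_\sigma[i]$ has distance at most $\alpha$ from $p$.
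- At time $\alpha+i\mu$: *some* disk in $L_\sigma[i]$ has distance at most $\alpha$ from $p$.

At a fixed tile, each statement implies the next one in time. This is immediate for a fixed $\alpha$. For the step from $\alpha+|L_\sigma|\mu$ to $\alpha+1-|L_\sigma|\mu$, it holds because the disks of $L_\sigma$ pairwise intersect.

By the defining inclusions, the statement at the departure of a ride implies the statement at its arrival. The statement at the start of $s_p$ is true. Hence, if $a(p,q)\le\alpha-i_q\mu$, the statement at that time in $\sigma_q$ is true, and $d(p,q)\le\alpha$.

For the converse, let $u,w$ be intersecting disks. We show that a traveler at $\sigma_u$ by time $\alpha+i_u\mu$ can reach $\sigma_w$ by time $\alpha+1-i_w\mu$. Choose a generic point $z$ in the interior of $u\cap w$, so that the segments $c_uz$ and $zc_w$ avoid the vertices of $\mathcal A$ and cross its curves transversally.

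Along $c_uz$, the function $\varphi_u$ increases at unit rate, and no other $\varphi_v$ increases faster. This is the familiar reason that additively weighted Voronoi cells are star-shaped [19]. Consequently, the set $\{v:\varphi_v\le\varphi_u\}$ only grows along the segment. This set is the prefix ending at $u$ in the current list. Outward rides therefore bring the traveler to each tile on the segment by time $\alpha+i\mu$, where $i$ is the position of $u$ in that tile.

In the tile containing $z$, wait until time $\alpha+1-j\mu$, where $j$ is the position of $w$. Along $zc_w$, the prefix ending at $w$ only shrinks. Inward rides thus bring the traveler to each tile on this segment by time $\alpha+1-j'\mu$, where $j'$ is the position of $w$ there. The last tile is $\sigma_w$, as required.

Applying this to each edge of a shortest path gives $a(p,q)\le d(p,q)-i_q\mu$. ∎

*Proof of Theorem 1.* Apply Theorem 2 to the timetable with parameter $\varepsilon/4$. Since $\lambda\le n$, preprocessing takes $O(\lambda(n\lambda^3)^{1+\varepsilon/4})=O(\lambda^4n^{1+\varepsilon})$ expected time. By Lemma 12, one earliest-arrival query answers a distance query.

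Next, preprocess the $n$ sites $s_p$. For each disk $q$, find the last site at $\sigma_q$, which gives $\max_p a(p,q)$. For $p=q$, the expression in Lemma 12 equals $\lceil2i_q\mu\rceil=1$, which does not exceed the eccentricity of $q$. That eccentricity is therefore $\lceil\max_p a(p,q)+i_q\mu\rceil$. The diameter is the largest of these $n$ values. ∎

### 7.2 Connectivity of planar temporal graphs

In a *temporal graph*, each edge has a finite set of time labels. The graph is *temporally connected* if every ordered pair of vertices is joined by a path on which one can choose increasing labels. Both strictly and weakly increasing labels are commonly considered.

**Corollary 2.** *Fix $\varepsilon>0$. For an $n$-vertex planar temporal graph with at most $\kappa$ distinct labels at each vertex, either version of temporal connectivity can be decided in $O(\kappa n^{1+\varepsilon})$ expected time.*

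*Proof.* Map the labels, in order, into $(0,1/2)$ and use them as departure times. Use duration zero for the weak version. For the strict version, use a positive duration less than $1/2$ and less than every gap between labels. Place a site with time 0 at each vertex. The graph is temporally connected exactly when the last site reaches every vertex before time 1. Theorem 2 tests this condition. ∎

## 8 Conclusion

We showed that the exact diameter, all eccentricities, and an exact distance oracle of a disk graph of small ply can be computed in almost-linear time. The proof replaces the nonplanar graph by a planar timetable and searches its Voronoi diagrams without using additivity of distances.

The factor $\lambda^4$ comes from constructing the timetable explicitly. It remains open whether an implicit construction gives $O(m^{1+\varepsilon})$ time for every connected disk graph with $m$ edges, and whether the result extends to pseudo-disks.
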